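\documentclass[onecolumn]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}

\title{The Exact-Repair Trade-off of\\ Rack-Aware Regenerating Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rack-aware regenerating codes limit the traffic between racks when a data
center rebuilds a failed node. Their trade-off between storage and cross-rack
repair bandwidth is known under functional repair. In this paper, we determine
the trade-off of linear codes under \emph{exact} repair, for all parameters.
It is a polygonal line with explicit corner points. With one node per rack, the
result proves, for linear codes, the conjecture of Elyasi and Mohajer that
cascade codes are optimal for every $(n,k,d)$; the whole trade-off was
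previously known for $d=k$ and for $k\le 3$. We also bound nonlinear codes.
Let $m$ be the largest number of complete racks among $k$ nodes, and let $d$ be
the number of helper racks. We show that nonlinear codes (i) cannot improve the
trade-off if $d=m$ or $m\le4$, and (ii) can never improve its first two or its
last two segments. Whether they can improve the other segments when $d>m\ge5$
is left open.
\end{abstract}

\section{Introduction}

Large storage systems keep their data in data centers, where the storage nodes
are housed in racks. To survive failures more cheaply than by replication, they
encode each file over $n$ nodes so that any $k$ nodes determine it. The price is
paid at repair time, because the direct way to rebuild one node is to download
the whole file.

\emph{Regenerating codes (RC)}, due to Dimakis \emph{et al.}
\cite{dimakis}, lower this price by letting each of $d$ helpers send a short
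function of its content. In a data center, the scarce resource is the bandwidth
between racks. Hou, Lee, Shum and Hu \cite{hou} therefore introduced
\emph{rack-aware regenerating codes (RRC)}, in which the helpers are whole racks
and only cross-rack traffic is counted. Their main theorem is a cut-set bound
that gives the trade-off between storage and cross-rack repair bandwidth under
\emph{functional repair}, where a new node may differ from the node it replaces.

In practice one wants \emph{exact repair}, which restores the lost content
itself. The cut-set bound is attained by exact-repair codes at the minimum
storage (MSRR) and minimum bandwidth (MBRR) points \cite{hou,chenbarg,zhou}.
Between these points the problem contains the exact-repair problem for RC,
which is the case of one node per rack. Elyasi and Mohajer \cite{cascade}
conjectured that their \emph{cascade codes} solve the latter problem. This is
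known for $k\le3$, and Tian \cite{tian2026} has recently proved it for $d=k$.
For $d>k\ge4$ it has, to our knowledge, remained open even for linear codes.

\subsection{Contributions}

Suppose that there are $r$ racks, and let $m=\lfloor kr/n\rfloor$. Our results
are as follows.
\begin{itemize}
\item First, we determine the exact-repair trade-off of linear RRC for all
$(n,k,r,d)$ with $1\le m\le d<r$ (Theorems~\ref{thm:bound}
and~\ref{thm:tradeoff}). The main step is a new converse, which replaces the
cut-set bound of \cite{hou} by a tight bound. For $r=n$ it proves the conjecture
of \cite{cascade} for linear codes. We also find exactly where the cut-set bound
is attained (Theorem~\ref{thm:cutset}).
\item Second, we prove bounds for arbitrary codes, again for all parameters
(Theorems~\ref{thm:general} and~\ref{thm:cases}). They give the whole trade-off
when $d=m$, which extends \cite{tian2026} to racks, and when $m\le 4$, which is
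new for $m=4<d$ even with one node per rack. In general they give four segments
of the trade-off, and they match the others asymptotically as $d\to\infty$. We
do not prove the conjecture for nonlinear codes in full.
\end{itemize}

\subsection{Paper Organization}

Section~\ref{sec:related} discusses earlier work and Section~\ref{sec:model}
fixes the model. Section~\ref{sec:tradeoff} states the trade-off, and
Section~\ref{sec:cons} constructs codes that attain it.
Section~\ref{sec:nonlinear} treats nonlinear codes. Section~\ref{sec:comp}
compares the bounds, and Section~\ref{sec:concl} concludes. The longer proofs
are in the appendices.

\section{Related Works}
\label{sec:related}

Work on the rack-aware model has concentrated on functional repair and on the
two extreme points. Prakash \emph{et al.} \cite{prakash} obtain the
functional-repair trade-off when the file is read from complete racks, and Hou
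\emph{et al.} \cite{hou} when it is read from arbitrary nodes. Explicit MSRR and
MBRR codes are given in \cite{chenbarg} and \cite{zhou}. The papers
\cite{prakash,hou,vertical} build rack-aware codes out of ordinary RC, and our
construction uses the same idea.

For ordinary RC, Shah \emph{et al.} \cite{shah} show that exact repair misses
most of the cut-set bound, and Tian \cite{tian433} shows that the gap does not
vanish for $(n,k,d)=(4,3,3)$. Outer bounds for general parameters appear in
\cite{duursma14,duursma,mt,sasidharan}, and the bound of Sasidharan \emph{et al.}
\cite{sasidharan} is tight for $k=3$. For $d=k$, the linear converse is due to
Prakash and Krishnan \cite{pk}, Elyasi \emph{et al.} \cite{emt} and Duursma
\cite{duursma}. The best known constructions for general parameters are the
cascade codes \cite{cascade} and the moulin codes of Duursma \emph{et al.}
\cite{moulin}, which have the same parameters.
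Table~\ref{tb:cmp} lists the known tight converses.

\begin{table}[t]
\caption{Cases in which the whole trade-off is determined. With one node per
rack, $m=k$.}
\label{tb:cmp}
\centering
\begin{tabular}{|l|c|c|c|c|}
\hline
 & Repair & Codes & Nodes per rack & Parameters\\
\hline\hline
Hou \emph{et al.} \cite{hou} & functional & arbitrary & any & all\\ \hline
\cite{pk,emt,duursma} & exact & linear & one & $d=k$\\ \hline
Sasidharan \emph{et al.} \cite{sasidharan} & exact & arbitrary & one & $k=3$\\ \hline
Tian \cite{tian2026} & exact & arbitrary & one & $d=k$\\ \hline
Theorem~\ref{thm:tradeoff} & exact & linear & any & all\\ \hline
Theorem~\ref{thm:cases} & exact & arbitrary & any & $d=m$ or $m\le4$\\ \hline
\end{tabular}
\end{table}

The works closest to ours are \cite{pk,duursma,tian2026}. Like
\cite{duursma14,pk}, our linear converse studies the parity checks that express
the repairs. The proofs for $d=k$ order the nodes and intersect subspaces
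repeatedly. We use instead relations with polynomial coefficients, which need no
ordering, and this symmetry is what lets us pass to $d>k$. Our nonlinear bounds
use the ordered chain rule of \cite{duursma} and conditional copies
\cite{zy}, a combination that Tian \cite{tian2026} used for $d=k$. The new step
there is a recursion that reuses the auxiliary variables produced at one stage
as side information about the remaining $d-m+1$ helpers at the next.

\section{System Model}
\label{sec:model}

We use the model of \cite{hou}. There are $r$ racks of $u=n/r$ nodes each. Write
$k=mu+t$ with $0\le t<u$, and assume $1\le m\le d\le r-1$. A file of $B$ symbols
over an alphabet of size $q$ is encoded so that each node holds $\alpha$ symbols.
An \emph{exact-repair code} must have two properties.
\begin{itemize}
\item Any $k$ nodes determine the file.
\item For every node and every set of $d$ other racks, each of these racks can
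compute $\beta$ symbols from its content so that the $d\beta$ symbols, together
with the other $u-1$ nodes of the node's own rack, determine the content of the
node.
\end{itemize}
The transmitted symbols may depend on the failed node and on the set of helpers.
The cross-rack repair bandwidth is $\gamma=d\beta$. The code is \emph{linear} if
the alphabet is a finite field and all encoding and repair maps are linear. A
triple $(\alpha,\beta,B)$ of nonnegative rationals is \emph{linearly achievable}
if some positive multiple of it is realized by a linear code.

Throughout the paper we write
\[
s=d-m+1,\qquad \omega=\alpha-s\beta,\qquad \delta=k\alpha-B .
\]
Thus $\omega$ measures the distance from the MSRR point, and $\delta$ is the
redundancy among $k$ nodes. With $z^+=\max\{z,0\}$, the cut-set bound
\cite[Theorem~1]{hou} reads
\begin{equation}
\delta\ \ge\ \sum_{i=0}^{m-1}(\omega-i\beta)^+ .
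\label{eq:cutset}
\end{equation}

\section{Optimal Trade-off Under Exact Repair}
\label{sec:tradeoff}

For $1\le y\le m-1$, define
\begin{equation}
\kappa_y=\sum_{j=0}^{y-1}s^j\binom{y-1}{j}\Big/\binom{m}{j+2}.
\label{eq:kappa}
\end{equation}
Our main result is the following upper bound on the file size.

\begin{theorem}
\label{thm:bound}
Every linear exact-repair code satisfies $\delta\ge\omega^+$ and, for
$x=1,2,\ldots,m-1$,
\begin{equation}
\beta\ \ge\ \sum_{y=1}^{x}\kappa_y\,(m\omega-y\delta).
\tag{$F_x$}
\end{equation}
\end{theorem}
The proof is given in Appendix~\ref{app:bound}.

To describe the trade-off, define for $x=1,2,\ldots,m+1$ the $x$-th
\emph{corner point} $(\alpha_x,\beta_x,B_x)$ by
\begin{equation}
\alpha_x=\sum_{i+j=x-1}(s-1)^i\binom mj,\qquad
\beta_x=\sum_{i+j=x-2}(s-1)^i\binom{m-1}j,\qquad
B_x=k\alpha_x-\binom mx,
\label{eq:corner}
\end{equation}
where $i,j\ge0$ and $0^0=1$. The next theorem shows that
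Theorem~\ref{thm:bound} cannot be improved.

\begin{theorem}
\label{thm:tradeoff}
A triple $(\alpha,\beta,B)$ is linearly achievable if and only if it satisfies
the inequalities of Theorem~\ref{thm:bound}. The largest such $B$ is $k\alpha$
if $\alpha\le s\beta$. Otherwise, it is $cB_x+c'B_{x+1}$, where
\[
(\alpha,\beta)=c\,(\alpha_x,\beta_x)+c'(\alpha_{x+1},\beta_{x+1}),\qquad
c,c'\ge0,\quad 1\le x\le m .
\]
\end{theorem}
\begin{proof}
See Appendix~\ref{app:tradeoff}.
\end{proof}

For a file of unit size, the optimal pairs $(\alpha,\gamma)$ therefore form the
polygonal line through the points $(\alpha_x/B_x,\,d\beta_x/B_x)$. Corner point
$m+1$ is $(s^m,s^{m-1},ks^m)$, the MSRR point. Corner point $2$ is
$(d,1,kd-\binom m2)$, the MBRR point. Corner point $1$ is $(1,0,k-m)$, where
every rack has a local parity check; it stores nothing when $u=1$ and is then
omitted from the line.

\textbf{Remark.} For $u=1$, the points with $x\ge2$ are those of the cascade
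codes. Hence cascade codes and space sharing are optimal among linear RC for all
$(n,k,d)$. For general $u$, the least value of $\delta$ depends only on
$\alpha,\beta,m,d$. Larger racks thus do nothing to reduce the loss caused by
exact repair.

We can now say when exact repair is as good as functional repair.

\begin{theorem}
\label{thm:cutset}
If $m\le2$, linear codes attain the bound~\eqref{eq:cutset} for all $\alpha$ and
$\beta$. If $m\ge3$, they attain it if and only if
\[
\alpha\ge d\beta\qquad\text{or}\qquad
\alpha\le s\beta+\frac{\beta}{1+s+\cdots+s^{m-2}} .
\]
\end{theorem}
\begin{proof}
See Appendix~\ref{app:tradeoff}.
\end{proof}

\section{Exact-Repair Constructions for All Corner Points}
\label{sec:cons}

We rely on the following known result, stated in our notation.

\begin{theorem}[{\cite[Theorem~1]{cascade}; see also \cite{moulin}}]
\label{thm:cascade}
Let $1\le m\le d<r$ and $2\le x\le m+1$. Over every finite field with at least
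$r$ elements there is a linear code on $r$ nodes with file size
$m\alpha_x-\binom mx$ and $\alpha_x$ symbols per node, such that any $m$ nodes
determine the file and any $d$ nodes can repair any other node exactly by
sending $\beta_x$ symbols each.
\end{theorem}

For $x=1$ the zero code has these properties.

\begin{theorem}
\label{thm:cons}
Over every finite field of size $q>\binom nk$, each corner
point~\eqref{eq:corner} is realized by a linear exact-repair code.
\end{theorem}
\begin{proof}
\textbf{Construction.} Put $\alpha=\alpha_x$ and $\delta=\binom mx$, and note
that $q>\binom nk\ge r$. Let $\mathcal C\subseteq(\FF_q^{\alpha})^r$ be the code
of Theorem~\ref{thm:cascade}. Write $c_{h,i}\in\FF_q^\alpha$ for the content of
node $i$ in rack $h$, and let
\[
\mathcal D=\Big\{(c_{h,i}) : \Big(\sum_{i=1}^u c_{h,i}\Big)_{h=1}^r\in\mathcal C\Big\}.
\]
Our code will be a subspace of $\mathcal D$.

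\textbf{Repair.} Each helper rack adds up its nodes and applies the helper map
of $\mathcal C$. This yields the sum of the nodes in the damaged rack, from which
the new node subtracts the $u-1$ survivors.

\textbf{File Recovery.} Let $E$ be a set of $k$ nodes, containing $f\le m$
complete racks. Every other rack has a node outside $E$, which can adjust the
sum of that rack freely. So the projection of $\mathcal D$ to $E$ is constrained
only in that the $f$ sums must lie in the corresponding projection of
$\mathcal C$. The latter has dimension at least
$m\alpha-\delta-(m-f)\alpha=f\alpha-\delta$. Hence the kernel $N_E$ of the
projection of $\mathcal D$ to $E$ has codimension at least $k\alpha-\delta=B_x$.

Choose $g_1,\ldots,g_{B_x}\in\mathcal D$ in turn, with $g_j$ outside
$N_E+\mathrm{span}(g_1,\ldots,g_{j-1})$ for every $E$. This is possible because
fewer than $q$ proper subspaces cannot cover $\mathcal D$. The span of the $g_j$
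has dimension $B_x$ and meets every $N_E$ trivially.
\end{proof}

\section{Bounds for Nonlinear Codes}
\label{sec:nonlinear}

We now drop linearity. For $0\le y<i\le m$, define linear forms $T_y(i)$ in
$\beta,\omega,\delta$ by $T_0(i)=\binom i2\beta$, $T_y(y+1)=0$, and
\begin{equation}
T_y(i+1)=\frac{(s-1)T_y(i)+T_{y-1}(i)-i\omega+y\delta}{s}
\qquad(1\le y<i<m).
\label{eq:T}
\end{equation}

\begin{theorem}
\label{thm:general}
Every exact-repair code, linear or not, satisfies $\delta\ge\omega^+$ and
\begin{equation}
m\omega-x\delta\le T_{x-1}(m)\qquad(1\le x\le m-1).
\label{eq:general}
\end{equation}
\end{theorem}
\begin{proof}
See Appendix~\ref{app:general}.
\end{proof}

Together with one further lemma, this recovers much of
Theorem~\ref{thm:bound}.

\begin{theorem}
\label{thm:cases}
The following statements hold for arbitrary exact-repair codes.
\begin{enumerate}
\item $(F_x)$ holds for $x\in\{1,2,m-1\}$, whenever $1\le x\le m-1$.
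\item If $d=m$, then $(F_x)$ holds for all $1\le x\le m-1$.
\item Fix $m$ and $\xi\in(1,m]$. As $d\to\infty$, every code with $\delta>0$ and
$m\omega=\xi\delta$ satisfies
\[
\beta\ge\big(1-O(1/d)\big)\sum_{1\le y<\xi}\kappa_y(m\omega-y\delta),
\]
where the implied constant depends only on $m$ and $\xi$.
\end{enumerate}
In particular, if $d=m$ or $m\le4$, then Theorem~\ref{thm:tradeoff} gives the
optimal trade-off among all codes.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:cases}.
\end{proof}

\section{Comparison}
\label{sec:comp}

\subsection{Comparison With the Cut-set Bound}

Take $(n,k,r,d)=(18,13,6,5)$, so that $m=4$ and $s=2$. The corner points are
$(1,0,9)$, $(5,1,59)$, $(11,4,139)$, $(15,7,194)$ and $(16,8,208)$. By
Theorem~\ref{thm:cases}, the optimal file size over all codes is
\[
B=\min\Big\{9\alpha+14\beta,\ \frac{97\alpha+46\beta}{9},\
\frac{197\alpha+49\beta}{17},\ 12\alpha+2\beta,\ 13\alpha\Big\}.
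\]
Table~\ref{tb:num} shows that it lies strictly between the cut-set bound and
space sharing of MSRR and MBRR codes.

\begin{table}[t]
\caption{File size for $(n,k,r,d)=(18,13,6,5)$ and $\beta=1$.}
\label{tb:num}
\centering
\begin{tabular}{|l|c|c|c|c|}
\hline
$\alpha$ & 2 & 3 & 4 & 5\\
\hline\hline
Cut-set bound \cite{hou} & 26 & 38 & 49 & 59\\ \hline
Optimal exact repair & 26 & $37+4/9$ & $48+2/9$ & 59\\ \hline
Space sharing of MSRR and MBRR codes & 26 & 37 & 48 & 59\\ \hline
\end{tabular}
\end{table}

\subsection{Comparison With Bounds for Ordinary RC}

Let $u=1$. Duursma's linear bound \cite{duursma}, applied to $k$ nodes with his
parameter $\ell$ equal to $k$, is $(F_x)$ with only the term $j=0$ kept
in~\eqref{eq:kappa}. For $k=6$, $d=8$ and $\omega=\delta>0$, this gives
$\beta\ge\omega$, whereas $(F_5)$ gives the sharp bound $\beta\ge121\omega$.

Near the minimum storage point, Shah \emph{et al.} \cite{shah} left open whether
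the cut-set bound can be met for $0<\omega\le\beta/(1+s)$. Cascade codes meet it
up to $\omega=\beta/(1+s+\cdots+s^{k-2})$. Since $(F_{m-1})$ holds for all codes,
no code meets it in the rest of that interval.

\section{Conclusions and Future Work}
\label{sec:concl}

We have determined the exact-repair trade-off of linear rack-aware regenerating
codes, and with it that of linear regenerating codes, for all parameters. For
nonlinear codes, the inequalities $(F_x)$ with $3\le x\le m-2$ and $d>m$ remain
unproved. The smallest case is $m=5$, $d=6$. There $(F_3)$ reads
$\beta\ge8.5\omega-4.6\delta$, while~\eqref{eq:general} gives
$\beta\ge9\omega-5\delta$. What is missing is an entropic substitute for
Lemma~\ref{lem:shift} below, whose proof multiplies parity checks by field
elements.

\appendices

\section{Proof of Theorem~\ref{thm:bound}}
\label{app:bound}

\subsection{Repair Checks}

Extending the field changes none of the parameters, so we may assume that it
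contains distinct elements $\theta_1,\ldots,\theta_{d+1}$. We use only racks
$1,\ldots,d+1$, and all sets of racks below are subsets of these. Let $W$ be the
space of parity checks satisfied by the contents of these racks. For $w\in W$,
let $\pi_lw$ be the block of $u\alpha$ coefficients of $w$ that belongs to
rack~$l$.

The repair of the first node of rack $h$ from the other $d$ racks is a system of
$\alpha$ parity checks. Let $W_h\subseteq W$ be their span. Their coefficients on
the repaired node form an identity matrix, and their coefficients on rack
$l\ne h$ are combinations of the $\beta$ functionals sent by that rack. Hence
\begin{equation}
\dim W_h=\alpha,\qquad \pi_h\text{ is injective on }W_h,\qquad
\dim\pi_lW_h\le\beta\quad(l\ne h).
\label{eq:checks}
\end{equation}
Let $K$ be a set of $m$ racks, so that $s$ racks lie outside $K$, and let
$V_K=\{w\in W:\pi_lw=0\text{ for all }l\notin K\}$. The racks in $K$ and $t$
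further nodes determine the file. So the projection of the code to $K$ has
dimension at least $B-t\alpha$, and
\begin{equation}
\dim V_K\le mu\alpha-(B-t\alpha)=\delta .
\label{eq:VK}
\end{equation}
For $h\in K$ we have $\dim(W_h\cap V_K)\ge\alpha-s\beta$ by~\eqref{eq:checks}.
This proves $\delta\ge\omega^+$. From now on let $m\ge2$.

\subsection{Three Inequalities}

For subspaces $A_h$ $(h\in I)$ of a vector space and an integer $y\ge0$, define
\[
\cK_y(A_h:h\in I)=\Big\{(w_h)\in\bigoplus_{h\in I}A_h:\
\sum_{h\in I}\theta_h^{\,e}w_h=0\ \text{ for }0\le e<y\Big\}.
\]
These spaces decrease with $y$. They vanish for $y\ge|I|$, because a Vandermonde
matrix is invertible. To see what they measure, suppose that the $A_h$ are
spanned by subsets of one basis. A basis vector that lies in exactly $x$ of them
then contributes $(x-y)^+$ to $\dim\cK_y$. We make no such assumption below.

Define the following averages:
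\begin{itemize}
\item $a_y$, the average of $\dim\cK_y(W_h:h\in I)$ over all $I$ with $|I|=m+1$;
\item $b_y$, the average of $\dim\cK_y(W_h:h\in K)$ over all $K$ with $|K|=m$;
\item $p_y$, the average of $\dim\cK_y(\pi_lW_h:h\in K)$ over all $K$ with
$|K|=m$ and all $l\notin K$.
\end{itemize}
Note that $p_0\le m\beta$.

Fix $y\ge1$. For $|I|=m+1$ and $l\in I$, let $W'_l\subseteq W_l$ be the
projection of $\cK_y(W_h:h\in I)$ to the summand $W_l$. The kernel of this
projection is $\cK_y(W_h:h\in I\setminus\{l\})$. Therefore
\begin{equation}
\text{the average of $\dim W'_l$ over all pairs $(I,l)$ is } a_y-b_y .
\label{eq:avg}
\end{equation}
The first two lemmas bound this average from above and from below.

\begin{lemma}
\label{lem:project}
For $y\ge1$, we have $a_y-b_y\le p_{y-1}-p_y$.
\end{lemma}
\begin{proof}
Fix $(I,l)$, put $K=I\setminus\{l\}$, and let
\[
L=\Big\{(v_h)\in\bigoplus_{h\in K}\pi_lW_h:\
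\sum_{h\in K}(\theta_h-\theta_l)\theta_h^{\,e}v_h=0\ \text{ for }0\le e<y-1\Big\}.
\]
Multiplying each $v_h$ by $\theta_h-\theta_l\ne0$ maps $L$ isomorphically onto
$\cK_{y-1}(\pi_lW_h:h\in K)$. Consider the map $\sigma(v)=\sum_hv_h$ on $L$. The
polynomials $1$ and $(z-\theta_l)z^e$, $0\le e<y-1$, span all polynomials of
degree less than $y$. So the kernel of $\sigma$ is $\cK_y(\pi_lW_h:h\in K)$, and
$\dim\sigma(L)$ has average $p_{y-1}-p_y$.

Let $w\in\cK_y(W_h:h\in I)$. Since $(z-\theta_l)z^e$ vanishes at $\theta_l$, the
tuple $(\pi_lw_h)_{h\in K}$ lies in $L$. Since $\sum_{h\in I}w_h=0$, its image
under $\sigma$ is $-\pi_lw_l$. Thus $\pi_lW'_l\subseteq\sigma(L)$. As $\pi_l$ is
injective on $W_l$, we get $\dim W'_l\le\dim\sigma(L)$. Now use~\eqref{eq:avg}.
\end{proof}

\begin{lemma}
\label{lem:shift}
For $y\ge1$, we have $(m+1)(a_y-b_y)\ge(y+1)a_y-ya_{y+1}$.
\end{lemma}
\begin{proof}
Fix $I$ and write $\cK_y$ for $\cK_y(W_h:h\in I)$. Let
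$Z=\{\sum_h\theta_h^{\,y}w_h:w\in\cK_y\}$, so that
$\dim Z=\dim\cK_y-\dim\cK_{y+1}$. Consider the map
\[
\Theta:\bigoplus_{h\in I}W'_h\to W^y,\qquad
\Theta(w)=\Big(\sum_h\theta_h^{\,e}w_h\Big)_{0\le e<y}.
\]
Its domain contains $\cK_y$, so its kernel is $\cK_y$.

Let $w\in\cK_y$ and $0\le e<y$. The tuple $(\theta_h^{\,y-e}w_h)_h$ also lies in
the domain. Its image has components $0,\ldots,e-1$ equal to zero and component
$e$ equal to $\sum_h\theta_h^{\,y}w_h$, which is an arbitrary element of $Z$. As
this holds for each of the $y$ values of $e$, the image of $\Theta$ has dimension
at least $y\dim Z$. Hence
\[
\sum_{h\in I}\dim W'_h\ge\dim\cK_y+y(\dim\cK_y-\dim\cK_{y+1}).
\]
Average over $I$ and use~\eqref{eq:avg}.
\end{proof}

\begin{lemma}
\label{lem:recover}
For $y\ge1$, we have $b_y\ge sp_y+m\omega-y\delta$.
\end{lemma}
\begin{proof}
Fix $K$, and let $U\subseteq W^y$ be the image of $\bigoplus_{h\in K}W_h$ under
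$w\mapsto(\sum_h\theta_h^{\,e}w_h)_{0\le e<y}$. Then
$\dim U=m\alpha-\dim\cK_y(W_h:h\in K)$. Applying $\pi_l$ to all $y$ components,
for $l\notin K$, maps $U$ onto a space of dimension at most
$m\beta-\dim\cK_y(\pi_lW_h:h\in K)$. The common kernel of these $s$ maps lies in
$(V_K)^y$, whose dimension is at most $y\delta$ by~\eqref{eq:VK}. Averaging over
$K$ gives $m\alpha-b_y\le y\delta+s(m\beta-p_y)$.
\end{proof}

\subsection{Combining the Inequalities}

Put $\nu_0=0$ and
\[
\lambda_y=\sum_{j=0}^{y-1}\frac{s^j\binom{y-1}j}{\binom m{j+1}}\quad(1\le y\le m),
\qquad
\nu_y=\sum_{j=0}^{y-1}\frac{s^j\binom{y-1}j}{m\binom{m-1}{j+1}}\quad(1\le y\le m-1).
\]
For $1\le y\le m-1$, these positive numbers satisfy
\begin{equation}
\lambda_{y+1}=\lambda_y+s\kappa_y,\qquad
\lambda_y+\kappa_y=(m+1)\nu_y,\qquad
\lambda_y=(m-y)\nu_y+(y-1)\nu_{y-1}.
\label{eq:weights}
\end{equation}
Each identity is checked by comparing coefficients of $s^j$. The first is
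Pascal's rule. The second follows from
\[
\frac1{\binom m{j+1}}+\frac1{\binom m{j+2}}=\frac{m+1}{m\binom{m-1}{j+1}} .
\]
The third follows from $(y-1)\binom{y-2}j=(y-1-j)\binom{y-1}j$ and
$(m-1-j)\binom m{j+1}=m\binom{m-1}{j+1}$.

Fix $1\le x\le m-1$. By Lemmas~\ref{lem:project}--\ref{lem:recover}, every
bracket in the sum
\[
\sum_{y=1}^x\Big(\lambda_y\big[p_{y-1}-p_y-a_y+b_y\big]
+\nu_y\big[(m-y)a_y+ya_{y+1}-(m+1)b_y\big]
+\kappa_y\big[b_y-sp_y-m\omega+y\delta\big]\Big)
\]
is nonnegative. By~\eqref{eq:weights}, the variables $a_1,\ldots,a_x$,
$b_1,\ldots,b_x$ and $p_1,\ldots,p_{x-1}$ cancel. What remains is
\begin{equation}
\sum_{y=1}^x\kappa_y(m\omega-y\delta)\le
\lambda_1p_0+x\nu_xa_{x+1}-\lambda_{x+1}p_x .
\label{eq:almost}
\end{equation}
For $y>x$, Lemmas~\ref{lem:project} and~\ref{lem:shift} and $a_y\ge a_{y+1}\ge0$
give
\[
(m+1)(p_{y-1}-p_y)\ge(y+1)a_y-ya_{y+1}\ge x(a_y-a_{y+1}).
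\]
Summing over $y>x$ yields $(m+1)p_x\ge xa_{x+1}$. Since $s\ge1$, we also have
$\lambda_{x+1}\ge\lambda_x+\kappa_x=(m+1)\nu_x$. Hence
$\lambda_{x+1}p_x\ge x\nu_xa_{x+1}$, and the right side of~\eqref{eq:almost} is
at most $\lambda_1p_0=p_0/m\le\beta$. This proves $(F_x)$. \qed

\section{Proofs of Theorems~\ref{thm:tradeoff} and~\ref{thm:cutset}}
\label{app:tradeoff}

Let $\omega_x=\alpha_x-s\beta_x$ and $\delta_x=\binom mx$ be the values of
$\omega$ and $\delta$ at corner point $x$.

\begin{lemma}
\label{lem:corner}
For $1\le x\le m+1$, we have $\omega_x=\binom{m-1}{x-1}=x\delta_x/m$. For
$1\le x\le m$, we have
\begin{equation}
\beta_x=\sum_{j=0}^{x-2}s^j\binom{m-2-j}{x-2-j}
=\delta_x\sum_{1\le y<x}\kappa_y(x-y).
\label{eq:betax}
\end{equation}
\end{lemma}
\begin{proof}
The numbers $\alpha_x$ and $\beta_x$ are the coefficients of $z^{x-1}$ in
\[
\frac{(1+z)^m}{1-(s-1)z}\qquad\text{and}\qquad
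\frac{z(1+z)^{m-1}}{1-(s-1)z}=\sum_{j\ge0}s^jz^{j+1}(1+z)^{m-2-j}.
\]
The first series minus $s$ times the second is $(1+z)^{m-1}$, which gives
$\omega_x$. The expansion of the second gives the first formula
in~\eqref{eq:betax}. The other formula follows from
$\binom{m-2-j}{x-2-j}=\binom mx\binom x{j+2}/\binom m{j+2}$ and
$\sum_{1\le y<x}\binom{y-1}j(x-y)=\binom x{j+2}$.
\end{proof}

By the lemma, $(F_x)$ is an equality at corner points $x$ and $x+1$, and
$\delta=\omega$ at corner points $m$ and $m+1$.

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Necessity is Theorem~\ref{thm:bound}. By Theorem~\ref{thm:cons} and direct sums,
every nonnegative rational combination of corner points is linearly achievable.
One may also lower $B$ or leave bandwidth unused. If $\alpha\le s\beta$, a
multiple of corner point $m+1$ achieves $B=k\alpha$, which is the most that
$\delta\ge0$ allows.

Let $\alpha>s\beta$. The ratio $\beta_x/\omega_x=m\sum_{y<x}\kappa_y(1-y/x)$
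increases strictly from $0$ as $x$ runs from $1$ to $m$, and
$\omega_{m+1}=0<\beta_{m+1}$. So $(\alpha,\beta)$ is a nonnegative rational
combination of two consecutive pairs $(\alpha_x,\beta_x)$ and
$(\alpha_{x+1},\beta_{x+1})$. The same combination of corner points is
achievable, and it meets $(F_x)$ (or $\delta\ge\omega$, if $x=m$) with equality.
That inequality is an upper bound on $B$. Hence every $B$ allowed by
Theorem~\ref{thm:bound} is at most $cB_x+c'B_{x+1}$, and is achievable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cutset}]
Let $\Delta$ be the least value of $\delta$ allowed by
Theorem~\ref{thm:tradeoff}, and let $\Delta_c\le\Delta$ be the right side
of~\eqref{eq:cutset}. Both vanish if $\omega\le0$. Between corner points $m$ and
$m+1$, both equal $\omega$. For $m\ge2$, both equal $m\omega-\binom m2\beta$
between corner points $1$ and $2$, that is, when $\alpha\ge d\beta$. This covers
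$m\le2$. Since $\omega_m=1$ and $\beta_m=1+s+\cdots+s^{m-2}$, it remains to show
for $m\ge3$ that $\Delta_c<\Delta$ strictly between corner points $2$ and $m$.

The function $\Delta_c$ is convex and homogeneous, and $\Delta$ is linear between
consecutive corner points. If $m=3$, then $\Delta_c$ is not linear between corner
points $2$ and $3$, since it has a kink at $\omega=\beta$, and the claim follows.
If $m\ge4$, it suffices to check the corner points $3\le x\le m-1$. There
$\delta_x=\sum_{i=0}^{m-1}\binom{m-1-i}{x-1}$ and
\[
\binom{m-1-i}{x-1}\ge\Big(\omega_x-i\binom{m-2}{x-2}\Big)^+\ge(\omega_x-i\beta_x)^+ .
\]
For $i=1$ the last inequality is strict, because the middle term is
$\binom{m-2}{x-1}>0$ and $\beta_x>\binom{m-2}{x-2}$ by~\eqref{eq:betax}.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}
\label{app:general}

Let the file be uniform, and take logarithms to base $q$. Again we use only racks
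$1,\ldots,d+1$. Let $X_h$ be the content of rack $h$. Let $S_{l,h}$ be the message
that rack $l$ sends when the first node of rack $h$ is repaired from the other
$d$ racks; it is a function of $X_l$, and $H(S_{l,h})\le\beta$. Write
\[
g_h=I\big(X_h;(S_{l,h})_{l\ne h}\big),\qquad
D(Y_1,\ldots,Y_j)=\sum_{i=1}^jH(Y_i)-H(Y_1,\ldots,Y_j).
\]
Put $\epsilon_h=u\alpha-H(X_h)\ge0$. Given the messages, $X_h$ is determined by
$u-1$ nodes, so $g_h\ge\alpha-\epsilon_h$. For a set $K$ of $m$ racks we have
$H(X_K)\ge B-t\alpha$, so $0\le D(X_K)\le\delta-\sum_{h\in K}\epsilon_h$.
Consequently
\begin{equation}
\sum_{h\in A}(g_h-s\beta)-yD(X_K)\ge|A|\,\omega-y\delta
\qquad(A\subseteq K,\ y\ge1).
\label{eq:basic}
\end{equation}
For $h\in K$ we also have
$g_h-s\beta\le I(X_h;X_{K\setminus\{h\}})\le D(X_K)$. With~\eqref{eq:basic}, this
proves $\delta\ge\omega^+$.

Call $P_1,\ldots,P_N$ \emph{local observations} if they are conditionally
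independent given $X_1,\ldots,X_N$ and the conditional law of $P_l$ depends only
on $X_l$. Any joint laws of the pairs $(X_l,P_l)$ can be realized in this way.
All auxiliary variables take finitely many values.

\begin{lemma}
\label{lem:sweep}
Let $m\le N\le d+1$, and let $P_1,\ldots,P_N$ be local observations. For $h\le m$,
put $Y_h=(X_1,\ldots,X_{h-1},P_h,\ldots,P_N)$ and
$R_h=(S_{l,h})_{l\le N,\,l\ne h}$. Then
\begin{align}
\sum_{l\le m}I(X_l;Y_l\mid P_l)&\le D(X_1,\ldots,X_m)+\sum_{m<l\le N}I(X_l;P_l),
\label{eq:rate}\\
I(X_h;Y_h,R_h)-I(X_h;Y_h)&\le\sum_{h<l\le m}I(S_{l,h};Y_l\mid P_l)
+\sum_{m<l\le N}H(S_{l,h}\mid P_l).
\label{eq:gain}
\end{align}
\end{lemma}
\begin{proof}
Let $D_l=D(X_1,\ldots,X_l,P_{l+1},\ldots,P_N)$ and $Z_l=(X_{<l},P_{>l})$. Since
$P_l - X_l - Z_l$ is a Markov chain,
\[
D_l-D_{l-1}=I(X_l;Z_l)-I(P_l;Z_l)=I(X_l;Y_l\mid P_l).
\]
So the left side of~\eqref{eq:rate} is $D_m-D_0\le D_m$. Moreover,
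\[
D_m=D(X_1,\ldots,X_m)+\sum_{m<l\le N}I(P_l;X_{\le m},P_{m+1},\ldots,P_{l-1}),
\]
and the term with index $l$ is at most $I(P_l;X_l)$ by data processing. This
proves~\eqref{eq:rate}.

The messages $S_{l,h}$ with $l<h$ are functions of $Y_h$. So the left side
of~\eqref{eq:gain} equals
\[
\sum_{h<l\le N}I(X_h;S_{l,h}\mid Y_h,S_{h+1,h},\ldots,S_{l-1,h}).
\]
The condition in the term with index $l$ includes $P_l$, so this term is at most
$H(S_{l,h}\mid P_l)$. Since $X_h$ and the condition are functions of
$(X_{<l},P_{\ge h})$, the term is also at most
$I(S_{l,h};X_{<l},P_{\ge h}\mid P_l)$. For $l\le m$ this equals
$I(S_{l,h};Y_l\mid P_l)$, because $(P_h,\ldots,P_{l-1})$ is conditionally
independent of $(X_l,P_{\ge l})$ given $X_{<l}$.
\end{proof}

The following quantity plays the role of $p_y$. For $l\notin A$ and $y\ge0$, let
\[
\phi_y(l,A)=\sup_P\Big\{\sum_{h\in A}I(S_{l,h};P)-yI(X_l;P)\Big\},
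\]
where $P$ ranges over the random variables jointly distributed with $X_l$. Let
$\phi_y(i)$ be its average over all $(l,A)$ with $|A|=i$, and let
$\Phi_y(i)=\sum_{j=0}^{i-1}\phi_y(j)$. We have $0\le\phi_y(j)\le j\beta$, and
$\phi_y(j)=0$ for $j\le y$. Hence $\Phi_0(i)\le\binom i2\beta$ and
$\Phi_y(y+1)=0$.

\begin{lemma}
\label{lem:rec}
For $y\ge1$ and $1\le i\le m$, we have
$\Phi_{y-1}(i)\ge\Phi_y(i)+s\phi_y(i)+i\omega-y\delta$.
\end{lemma}
\begin{proof}
Let $K=\{1,\ldots,m\}$, $A=\{m-i+1,\ldots,m\}$ and $A_l=\{h\in A:h<l\}$. Note that
$A_l=A$ for $l>m$. Apply Lemma~\ref{lem:sweep} with $N=d+1$, with $P_l$ constant
for $l\le m-i$ and arbitrary otherwise. Put
\[
v_l=\sum_{h\in A_l}I(S_{l,h};P_l)-yI(X_l;P_l).
\]
Summing~\eqref{eq:gain} over $h\in A$ gives
\[
\sum_{l\in A}\sum_{h\in A_l}I(S_{l,h};Y_l\mid P_l)\ge
\sum_{h\in A}\Big(g_h-s\beta-I(X_h;Y_h)+\sum_{l>m}I(S_{l,h};P_l)\Big).
\]
Use $Y_l$, which contains $P_l$, as a candidate in the definition of
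$\phi_{y-1}(l,A_l)$. By the last display, then~\eqref{eq:rate}, and
then~\eqref{eq:basic},
\begin{align*}
\sum_{l\in A}\phi_{y-1}(l,A_l)
&\ge\sum_{l\in A}\Big(\sum_{h\in A_l}I(S_{l,h};Y_l)-(y-1)I(X_l;Y_l)\Big)\\
&\ge\sum_{l\in A}v_l+\sum_{h\in A}(g_h-s\beta)
+\sum_{l>m}\sum_{h\in A}I(S_{l,h};P_l)-y\sum_{l\in A}I(X_l;Y_l\mid P_l)\\
&\ge\sum_{l\in A}v_l+\sum_{l>m}v_l+\sum_{h\in A}(g_h-s\beta)-yD(X_K)\\
&\ge\sum_{l\in A}v_l+\sum_{l>m}v_l+i\omega-y\delta .
\end{align*}
The $P_l$ can be chosen separately, so each $v_l$ may be replaced by its supremum
$\phi_y(l,A_l)$. Finally, average over all numberings of the $d+1$ racks.
\end{proof}

Since $\Phi_y(i+1)=\Phi_y(i)+\phi_y(i)$, Lemma~\ref{lem:rec} can be written as
\begin{equation}
\Phi_y(i+1)\le\frac{(s-1)\Phi_y(i)+\Phi_{y-1}(i)-i\omega+y\delta}{s}.
\label{eq:Phi}
\end{equation}
Comparing with~\eqref{eq:T}, we get $\Phi_y(i)\le T_y(i)$ by induction on $i$.
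Lemma~\ref{lem:rec} with $(y,i)=(x,m)$ gives
\begin{equation}
m\omega-x\delta\le\Phi_{x-1}(m),
\label{eq:top}
\end{equation}
and~\eqref{eq:general} follows. \qed

\section{Proof of Theorem~\ref{thm:cases}}
\label{app:cases}

We keep the notation of Appendix~\ref{app:general}. The inequality $(F_2)$ needs
one more lemma.

\begin{lemma}
\label{lem:two}
We have $m\,\phi_1(m-1)\ge3(m\omega-2\delta)$.
\end{lemma}
\begin{proof}
Let $K=\{1,\ldots,m\}$ and $D=D(X_K)$. We apply Lemma~\ref{lem:sweep} with $N=m$,
so that $R_h$ consists of the messages from $K\setminus\{h\}$. Put
$G=\sum_{h\in K}I(X_h;R_h)$. Then $G\ge\sum_{h\in K}(g_h-s\beta)$, and so
$G-2D\ge m\omega-2\delta$ by~\eqref{eq:basic}.

First take constant observations. Since $\sum_lI(X_l;X_{<l})=D$,
inequality~\eqref{eq:gain} gives $\sum_{h<l}I(S_{l,h};X_{<l})\ge G-D$, where the
sum is over pairs in $K$. Next take local observations such that $(X_l,P_l)$ has
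the law of $(X_l,X_{<l})$. Then $\sum_lI(X_l;P_l)=D$, so
$\sum_lI(X_l;Y_l)\le2D$ by~\eqref{eq:rate}. Now~\eqref{eq:gain} gives
\[
\sum_{h<l}I(S_{l,h};Y_l\mid P_l)\ge G+\sum_lI(X_l;Y_l\mid R_l)-2D .
\]
Adding the two estimates, we obtain
\begin{equation}
\sum_{h<l}I(S_{l,h};Y_l)\ge2G-3D+\sum_lI(X_l;Y_l\mid R_l).
\label{eq:forward}
\end{equation}
Reversing the order of $K$ yields variables $Y'_l$ that
satisfy~\eqref{eq:forward} with $h>l$ in place of $h<l$.

For each $l$, couple $Y_l$ and $Y'_l$ so that they are conditionally independent
given $(X_l,R_l)$. The variable $P=(R_l,Y_l,Y'_l)$ then satisfies
\[
I(X_l;P)\le I(X_l;R_l)+I(X_l;Y_l\mid R_l)+I(X_l;Y'_l\mid R_l).
\]
Use $P$ as a candidate for $\phi_1(l,K\setminus\{l\})$ and sum over $l$.
By~\eqref{eq:forward} and its reversed form,
\[
\sum_{l\in K}\phi_1(l,K\setminus\{l\})\ge2(2G-3D)-G=3(G-2D)\ge3(m\omega-2\delta).
\]
Averaging over $K$ finishes the proof.
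\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cases}]
For $1\le x\le m-1$, the vectors $(\omega_x,\delta_x)$ and
$(\omega_{x+1},\delta_{x+1})$ are linearly independent. So an inequality
$\beta\ge c\omega+c'\delta$ that is an equality at corner points $x$ and $x+1$
must be $(F_x)$.

1) For $x=1$, \eqref{eq:general} is $(F_1)$. For $x=m-1$, \eqref{eq:T} gives
$sT_y(y+2)=T_{y-1}(y+1)-(y+1)\omega+y\delta$, and $T_0(2)=\beta$.
So~\eqref{eq:general} becomes
\[
\beta\ge\sum_{y=1}^{m-1}s^{y-1}\big((y+1)\omega-y\delta\big).
\]
At $(\omega,\delta)=(1,1)$ and $(m-1,m)$, the right side equals $\beta_m$ and
$\beta_{m-1}$, respectively, by~\eqref{eq:betax}. Hence this is $(F_{m-1})$.

For $x=2$ and $m\ge3$, use Lemma~\ref{lem:rec} with $(y,i)=(1,m-1)$, followed
by~\eqref{eq:top} and Lemma~\ref{lem:two}:
\begin{align*}
\binom{m-1}2\beta
&\ge\Phi_1(m)+(s-1)\phi_1(m-1)+(m-1)\omega-\delta\\
&\ge\Big(1+\frac{3(s-1)}m\Big)(m\omega-2\delta)+(m-1)\omega-\delta\\
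&=\frac{m-2}m(m\omega-\delta)+\frac{m-2+3s}m(m\omega-2\delta).
\end{align*}
Dividing by $\binom{m-1}2$ gives $(F_2)$.

2) If $s=1$, then $T_y(i+1)=T_{y-1}(i)-i\omega+y\delta$,
and~\eqref{eq:general} becomes
\[
\binom{m-x+1}2\beta\ge\sum_{y=1}^x\big((m-x+y)\omega-y\delta\big).
\]
Here $\beta_x=\binom{m-1}{x-2}$. Both sides equal $\delta_x(m-x)x(x-1)/(2m)$ at
corner point $x$, and both equal $\delta_{x+1}(m-x+1)x(x+1)/(2m)$ at corner point
$x+1$. Hence this is $(F_x)$.

3) Since $\omega>0$ and $\Phi_y\ge0$, \eqref{eq:Phi} gives
$\Phi_y(i+1)\le\Phi_y(i)+(\Phi_{y-1}(i)+y\delta)/s$. By induction on $y$,
\[
\Phi_y(i)\le\binom i{y+2}\beta s^{-y}+C\delta/s\qquad(0\le y<m,\ 1\le i\le m),
\]
where $C$ depends only on $m$. Take $x=\lceil\xi\rceil-1$ in~\eqref{eq:top}. Then
\[
\beta\ge(\xi-x-C/s)\,\delta s^{x-1}\Big/\binom m{x+1}.
\]
On the other hand, \eqref{eq:kappa} shows that
$\sum_{y\le x}\kappa_y(m\omega-y\delta)
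=(1+O(1/s))(\xi-x)\,\delta s^{x-1}/\binom m{x+1}$.
As $s=d-m+1$, the claim follows.

Finally, if $m\le4$, then $\{1,2,m-1\}$ contains every $x$ with $1\le x\le m-1$.
\end{proof}

\end{document}
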